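\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sL}{\mathscr L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ins}{\mathsf{Ins}}

\title[Fluctuations of longest convex chains]{Fluctuations of longest convex chains are polynomial and not Tracy--Widom}
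\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sL_n$ be the length of the longest convex chain among $n$ i.i.d.\ points in a triangle. Does $\sL_n$ fluctuate like the longest increasing subsequence? We show that it does not. For uniform points, no centering and scaling of $\sL_n$ converges to a Tracy--Widom law or to a Gaussian law. The obstruction is a nondegenerate subsequential limit whose lower tail is at most $\exp(-u^{3+c})$. To construct this limit, we first prove that the fluctuations diverge at a polynomial rate: for every density bounded above and below, no value of $\sL_n$ has probability greater than $Cn^{-c}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cT$ be the triangle spanned by $(0,0)$, $(1,0)$ and $(1,1)$. Points $z_1,\dots,z_k\in\cT$, listed from left to right, form a \textit{convex chain} of length $k$ if the polygonal line from $(0,0)$ through $z_1,\dots,z_k$ to $(1,1)$ has strictly increasing slopes. Ambrus and B\'ar\'any \cite{AB} proved that the longest convex chain among $n$ uniform points has length asymptotic to $\alpha n^{1/3}$. Bates and Sen \cite{BS} found the leading term for every continuous density.

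This paper concerns the next order. The natural comparison is with the longest monotone chain in a square. That model has Tracy--Widom fluctuations \cite{BDJ} and is a basic member of the $(1+1)$-dimensional Kardar--Parisi--Zhang (KPZ) class. Bates and Sen make this comparison, observe that convex chains have no fluctuation theory so far, and ask for the order of the fluctuations \cite[Section 1.5]{BS}. Even their divergence is left as a conjecture there.

We prove that the fluctuations grow at least like a power of $n$ (Theorem~\ref{thm:anti}). We then construct a nondegenerate subsequential limit and bound its lower tail (Theorem~\ref{thm:limit}). This tail is too thin for a Tracy--Widom law, so convex chains and monotone chains lie in different universality classes (Theorem~\ref{thm:notKPZ}).

\subsection{Definitions and assumptions}
Let $\sL_n$ be the maximum length of a convex chain among $n$ independent samples from a probability density $\fp$ on $\cT$. We assume that
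\begin{equation}\label{H}\tag{H}
2\fc\le\fp\le2\fC\quad\text{for some constants $0<\fc\le\fC<\infty$.}
\end{equation}
Continuity is not required. The \textit{uniform case} is $\fp\equiv2$. In that case, \cite[Theorem 1.1]{AB} states that
\begin{equation}\label{alpha}
\alpha:=\lim_{n\to\infty}n^{-1/3}\,\E\sL_n\quad\text{exists and lies in $(0,\infty)$.}
\end{equation}

\subsection{Main results}

We begin with the lower bound on fluctuations.

\begin{theorem}[Polynomial fluctuations]\label{thm:anti}
Assume \eqref{H}. There are $c,C>0$, depending only on $\fc$ and $\fC$, such that
\[
\max_k\P(\sL_n=k)\le Cn^{-c}\quad\text{for all $n\ge1$.}
\]
In particular, $\operatorname{Var}(\sL_n)\ge n^c$ for all large $n$.
\end{theorem}

The remaining results are for uniform samples.

\begin{theorem}[A subsequential limit with a thin lower tail]\label{thm:limit}
In the uniform case, there are $c>0$, integers $n_i\to\infty$, numbers $b_i\ge n_i^c$, and a nonconstant random variable $X$ such that
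\[
\frac{\sL_{n_i}-\alpha n_i^{1/3}}{b_i}\to X\quad\text{in law},
\qquad\text{and}\qquad
\P(X<-u)\le\exp(-u^{3+c})\quad\text{for all large $u$.}
\]
\end{theorem}

The Tracy--Widom law of any index $\beta>0$ has lower tail $\exp(-(\beta/24+o(1))u^3)$ \cite[Theorem 1.3]{RRV}. This leads to our main conclusion.

\begin{theorem}[No Tracy--Widom or Gaussian limit]\label{thm:notKPZ}
In the uniform case, suppose that $(\sL_n-a_n)/a_n'$ converges in law to a nonconstant random variable $X'$, for some $a_n\in\R$ and $a_n'>0$. Then
\[
\lim_{u\to\infty}u^{-3}\log\P(X'<-u)=-\infty.
\]
In particular, $X'$ is not Gaussian, and neither $X'$ nor $-X'$ has a Tracy--Widom law of any index.
\end{theorem}

Theorem~\ref{thm:anti} also gives information about the mean.

\begin{theorem}[Correction to the mean]\label{thm:mean}
In the uniform case, $\alpha n^{1/3}-\E\sL_n\to\infty$. For some $c>0$, this difference exceeds $n^c$ for infinitely many $n$.
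\end{theorem}

The exponents produced by our proofs are small. We do not identify the true fluctuation exponent, and we do not prove convergence along the full sequence.

\subsection{Related literature}

Both \cite{AB} and \cite[Proposition 3.6]{BS} bound the fluctuations of $\sL_n$ from above by $n^{1/6+o(1)}$. We know of no earlier lower bound, and of no earlier result on limit laws.

For non-integrable planar growth models, lower bounds of order $\sqrt{\log n}$ were proved in \cite{NP,BC,DHHX,E}. Those arguments rely on a path having about $r$ possible positions at distance $r$ from its start. A convex chain has at least order $r^2$ possible positions, so they do not give divergence here. Our argument instead uses the fact that an entropy of logarithmic size has bounded increments on average over scales. This observation was used for random walks by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}.

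The proof of Theorem~\ref{thm:limit} adapts several ideas from first- and last-passage percolation. Working at record scales follows Basu, Sidoravicius and Sly \cite{BSS}; see also Armstrong and Bou-Rabee \cite{ABR} for a related multiscale analysis. Ganguly and Hegde \cite{GH} obtained the lower tail exponent $3$ in planar last-passage percolation from many disjoint paths, assuming a priori estimates at the KPZ scale. Lemma~\ref{lem:rate} is a doubling argument in the spirit of Alexander \cite{A}. The first assertion of Theorem~\ref{thm:mean} is an analogue of a result of Nakajima \cite{N}.

\subsection{Ideas behind the proofs}\label{sec:ideas}

This subsection is heuristic.

\textit{Polynomial fluctuations.} Adding a point in a small triangle next to an edge of the optimal chain lengthens that chain and changes nothing else. Suppose that $\sL_n=k$ has probability $p$. We consider probability densities that grow by a factor $e^s$ under every such insertion in a given window, and that are close in relative entropy to the law conditioned on $\sL_n=k$. At the largest scale we can achieve $s\approx p$. Each time the window shrinks by a constant factor, we can multiply $s$ by a constant larger than $1$, essentially by raising the density to a power $1+\delta$. The gain is of order $\delta$, while the entropy cost is of order $\delta^2$. But a probability density cannot grow too quickly under insertion. After order $\log n$ steps, this forces $p\le n^{-c}$.

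\textit{The lower tail.} Put $N=n^{1/3}$, and change coordinates so that the points have constant intensity and the limit curve is $y=x^2$, $0\le x\le N$. A chain following $y=x^2+f(x)$ loses about $\frac{\alpha}{36}\int(f'')^2$ points. Suppose that the fluctuations have order $N^\chi$, and cut $[0,N]$ into $K$ blocks. For a total loss of order $u=K^{1-\chi}$ standard deviations, the chain can choose among $K^2$ disjoint corridors. A larger loss requires a positive fraction of all $K^3$ blocks to be poor. The lower tail should therefore be $\exp(-u^{3/(1-\chi)})$. Monotone chains have only $K$ corridors and $\chi=1/3$, which gives $\exp(-u^3)$. The two tails could agree only if $\chi=0$ for convex chains, and Theorem~\ref{thm:anti} rules this out.

\subsection{Open problems}
\begin{enumerate}
\item Does $\sL_n$, suitably normalized, converge along the full sequence?
\item What is the fluctuation exponent? The energy $\int(f'')^2$ is that of the stiff directed lines studied by Boltz and Kierfeld \cite{BK}, who give evidence that such lines in the plane behave like ordinary directed polymers in $3+1$ dimensions. We expect convex chains to belong to this class.
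\item Is $\alpha=3$, as conjectured in \cite{AB}? Our results do not decide this. Theorem~\ref{thm:mean} shows that numerical estimates must allow for a divergent correction.
\end{enumerate}

\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line and depend only on $\fc,\fC$. We write $t^\pm=\max(\pm t,0)$. For a planar set $\cS$ and an interval $I$, we write $\cS_I=\cS\cap(I\times\R)$ and $\cS_{<t}=\cS_{(-\infty,t)}$.

\subsection{Organization of the paper}
Section~\ref{sec:inputs} sets up a Poisson model. Section~\ref{sec:anti} proves anti-concentration. Section~\ref{sec:local} selects good scales and shows that, at these scales, longest chains are localized and fluctuations are nondegenerate. Section~\ref{sec:tail} bounds the lower tail. The four theorems are deduced in Section~\ref{sec:proofs}.

\section{Common inputs}\label{sec:inputs}

\subsection{Flags and bending energy}

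A \textit{flag} is a triple $u=(x,y,p)$, viewed as a point together with a line of slope $p$ through it. Let $v=(x',y',p')$ be another flag. We write $u\prec v$ if $h:=x'-x>0$ and the chord slope $\bar p=(y'-y)/h$ satisfies $p<\bar p<p'$. The two lines and the chord then bound an open triangle $\triangle(u,v)$.

A \textit{chain from $u$ to $v$} is a finite set of points with distinct abscissae in $(x,x')$ such that the polygonal line from $(x,y)$ through these points to $(x',y')$ has strictly increasing slopes, all in $(p,p')$. Subsets of chains are chains. If $u\prec w\prec v$, then $\triangle(u,w)$ and $\triangle(w,v)$ lie in $\triangle(u,v)$, and the union of a chain from $u$ to $w$ with a chain from $w$ to $v$ is a chain from $u$ to $v$.

Let $o_m=(m,m^2,2m)$ be the tangent flags of the parabola $y=x^2$, and let $o=o_0$. We measure displacement from the parabola by
\[
\eta=y-x^2\qquad\text{and}\qquad\pi=p-2x.
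\]
Note that $|\eta|\le m^2/4$ on $\triangle(o,o_m)$. For $u\prec v$, define $A,B>-1$ by $\bar p-p=h(1+A)$ and $p'-\bar p=h(1+B)$. Equivalently,
\[
A=\frac{\eta(v)-\eta(u)-h\pi(u)}{h^2},\qquad B=\frac{h\pi(v)-\eta(v)+\eta(u)}{h^2}.
\]
The \textit{affine length} and the \textit{energy} of the pair are
\begin{align*}
\ell(u,v)&:=\big(4\operatorname{Area}\triangle(u,v)\big)^{1/3}=h\Big(\frac{2(1+A)(1+B)}{2+A+B}\Big)^{1/3},\\
\cE(u,v)&:=h+\tfrac16\big(\pi(v)-\pi(u)\big)-\ell(u,v).
\end{align*}
Thus $\ell(o,o_m)=m$ and $\cE(o,o_m)=0$. Since $\ell+\cE$ is additive, for $u\prec w\prec v$ we have
\begin{equation}\label{loss}
\ell(u,v)-\ell(u,w)-\ell(w,v)=\cE(u,w)+\cE(w,v)-\cE(u,v).
\end{equation}
Finally, let $\cQ(u,v)=\frac1{36}\int_x^{x'}(f'')^2$, where $f$ is the polynomial of degree at most three with $(f,f')=(\eta,\pi)$ at both flags.

\begin{lemma}[Size of the energy]\label{lem:energy}
Let $\varrho=|A|+|B|$. Then $\cE\ge ch\min(\varrho,\varrho^2)$ and $\ell\le C(h+\cE)$. As $\varrho\to0$, we have $\cE=(1+O(\varrho))\cQ$.
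\end{lemma}

\begin{proof}
We have $\cE/h=1+(A+B)/6-H^{1/3}$, where $H$ is the harmonic mean of $1+A$ and $1+B$. Taylor expansion gives
\[
\cE/h=\tfrac1{36}(A+B)^2+\tfrac1{12}(A-B)^2+O(\varrho^3).
\]
The quadratic part equals $\cQ/h$, because $f''(x+th)=A+B+6(B-A)(t-\frac12)$. Next, $H\le1+(A+B)/2$ with equality only if $A=B$, and $(1+t)^{1/3}<1+t/3$ for $t\ne0$. So $\cE/h$ extends continuously to $[-1,\infty)^2$ and vanishes only at the origin. It is asymptotic to $\varrho/6$ at infinity. This proves the lower bound on $\cE$. The bound on $\ell$ follows from $\ell\le h(1+\varrho)$.
\end{proof}

\subsection{The Poisson model}

\begin{lemma}[Poissonization]\label{lem:poisson}
Assume \eqref{H}, and construct all $\sL_k$ from one sequence of samples. If $\Pi$ is an independent Poisson variable with mean in $[n,n+1]$, then $\E|\sL_\Pi-\sL_n|\le Cn^{-1/6}$.
\end{lemma}

\begin{proof}
The sequence $\sL_k$ is nondecreasing. Passing to a random subsample shows that $\E\sL_k/k$ is nonincreasing. Hence $\E|\sL_k-\sL_n|\le|k-n|\,\E\sL_n/n$. Now use $\E|\Pi-n|\le C\sqrt n$ and $\E\sL_n\le Cn^{1/3}$ \cite[Proposition 3.6(c)]{BS}.
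\end{proof}

Except in Section~\ref{sec:anti}, $\omega$ is a Poisson process of intensity $4$ on $\R^2$. Let $T(u,v)$ be the maximum size of a chain from $u$ to $v$ contained in $\omega$, and put
\[
Z(u,v)=T(u,v)-\alpha\ell(u,v),\qquad T(m)=T(o,o_m),\qquad Z(m)=Z(o,o_m).
\]
By affine invariance, $T(u,v)$ has the law of $T(\ell(u,v))$. Likewise $T(m)$ has the law of $\sL_\Pi$ in the uniform case, with $\E\Pi=m^3$. By concatenation, $\E T(m)$ is superadditive, so \eqref{alpha} and Lemma~\ref{lem:poisson} give
\[
\E T(m)\le\alpha m\qquad\text{and}\qquad\E T(m)/m\to\alpha.
\]
Our measure of fluctuations is the continuous nondecreasing function
\[
S(m):=\sup_{0<\ell\le m}\E Z(\ell)^-\le\alpha m.
\]
Since $\E Z(m)\le0$, we also have $\E Z(m)^+\le S(m)$.

The size $F$ of the largest subset of independent samples with a hereditary property satisfies $\P(|F-\E F|\ge t)\le2\exp(-t^2/(2\E F+t))$ \cite{BLM}. Approximating the Poisson process by binomial ones, we get
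\begin{equation}\label{conc}
\P\big(|T(m)-\E T(m)|\ge t\big)\le2\exp\Big(-\frac{t^2}{2\alpha m+t}\Big).
\end{equation}

The reflection $(x,y)\mapsto(m-x,\,y-2mx+m^2)$ preserves area, convexity and energy, and it exchanges $o$ with $o_m$. So each estimate below for pairs $(o,w)$ has a mirror version for pairs $(w,o_m)$.

\begin{lemma}[Splitting a chain]\label{lem:split}
Let $\cC\subset\omega$ be a longest chain from $o$ to $o_m$. There is a continuous path of flags $(w_x)_{0\le x\le m}$ from $o$ to $o_m$, passing through every point of $\cC$, such that $w_x$ has abscissa $x$. For $0<x<m$, the flag $w=w_x$ satisfies $o\prec w\prec o_m$ and $T(m)\le T(o,w)+T(w,o_m)+1$. Equivalently,
\begin{equation}\label{split}
Z(m)\le\big[Z(o,w)-\alpha\cE(o,w)\big]+\big[Z(w,o_m)-\alpha\cE(w,o_m)\big]+1.
\end{equation}
\end{lemma}

\begin{proof}
Give each point of $\cC$ a slope strictly between those of its two edges, and join consecutive flags by parabolic arcs tangent to both. This produces a strictly convex $C^1$ curve. Let $w_x$ be its tangent flags. The points of $\cC$ to the left of $w_x$ form a chain from $o$ to $w_x$, and similarly on the right. The form \eqref{split} follows from \eqref{loss}.
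\end{proof}

\begin{lemma}[Union bound over flags]\label{lem:union}
For every nondecreasing function $\psi\ge0$,
\[
\P\big(T(o,w)>\psi(\ell(o,w))+2\text{ for some }o\prec w\prec o_m\big)\le m^6\sup_{\ell\le m}\P\big(T(\ell)>\psi(\ell)\big).
\]
\end{lemma}

\begin{proof}
Given such a flag $w$, let $z,z'$ be the last two points of a longest chain from $o$ to $w$. Let $w'$ be the flag at $z$ pointing to $z'$. Then $o\prec w'\prec w$ and $T(o,w')\ge T(o,w)-2>\psi(\ell(o,w'))$. The variable $T(o,w')$ depends only on points strictly to the left of $z$. Apply the Mecke formula to the pairs $z,z'\in\omega\cap\triangle(o,o_m)$.
\end{proof}

\begin{lemma}[A crude upper bound]\label{lem:rate}
We have $S(m)\le Cm^{2/3}$ for all $m>0$.
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:split}, use continuity to choose $w$ with $\ell(o,w)=\ell(w,o_m)$. By \eqref{loss}, this common value is at most $m/2$. Apply Lemma~\ref{lem:union} and its mirror version with $\psi(\ell)=\E T(\ell)+m^{2/3}$. By \eqref{conc}, with probability tending to one,
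\[
\E T(m)-m^{2/3}\le T(m)\le2\,\E T(m/2)+2m^{2/3}+5.
\]
So $\E T(m)/m\le\E T(m/2)/(m/2)+4m^{-1/3}$ for large $m$. Summing over the scales $2m,4m,\dots$ gives $\alpha m-\E T(m)\le Cm^{2/3}$. One more use of \eqref{conc} finishes the proof.
\end{proof}

\section{Anti-concentration}\label{sec:anti}

In this section, $\omega$ is a Poisson process on $\triangle(o,o_N)$ whose intensity measure $\Lambda$ has density between $4\fc$ and $4\fC$. All chains go from $o$ to $o_N$, and $T(N)$ is the maximum size of a chain in $\omega$. We prove the following.

\begin{proposition}[No large atoms]\label{prop:anti}
We have $\max_k\P(T(N)=k)\le CN^{-c}$.
\end{proposition}

Throughout, we may assume that $N$ is large.

\subsection{Inserting points into the optimal chain}

Order the finite subsets of the plane first by cardinality. Between two sets of equal cardinality, prefer the one that contains the lexicographically first point of their symmetric difference. This is a total order, and a comparison is unaffected if the same new points are added to both sets. For a finite set $\cS$, let $\gamma(\cS)$ be the largest chain contained in $\cS$.

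\begin{lemma}[Properties of the optimal chain]\label{lem:canon}\
\begin{enumerate}
\item[(a)] If $z\notin\cS$ and $\gamma(\cS)\cup\{z\}$ is a chain, then $\gamma(\cS\cup\{z\})=\gamma(\cS)\cup\{z\}$.
\item[(b)] Let $r\le t$. Given $\cS_{<t}$, the set $\gamma(\cS)_{<r}$ has at most $(\#\cS_{<t}+1)^2$ possible values.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A chain in $\cS\cup\{z\}$ that avoids $z$ is shorter than $\gamma(\cS)\cup\{z\}$. Any other chain is $\cC\cup\{z\}$ for a chain $\cC\subset\cS$, and $\cC\le\gamma(\cS)$.

(b) Suppose that $\cS_{<t}=\cS'_{<t}$, and that $\cC=\gamma(\cS)_{<r}$ and $\cC'=\gamma(\cS')_{<r}$ have the same last two points. Replacing $\cC$ by $\cC'$ in $\gamma(\cS)$ gives a chain in $\cS$, so $\cC'\le\cC$. By symmetry $\cC=\cC'$. Thus each possible value has at most one point or is determined by its last two points.
\end{proof}

For a finite set $\cC$ and an interval $I$, let $\Ins_I(\cC)$ be the set of points $z\in\triangle(o,o_N)$ with the following property. There are four consecutive points $z_1,z_2,z_3,z_4$ of $\cC_I$ such that the polygonal line $z_1z_2zz_3z_4$ has strictly increasing abscissae and slopes. If $\cC$ is a chain, then so is $\cC\cup\{z\}$.

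Let $J$ be the largest integer with $8^J\le\sqrt N$. Given a shift $\tau\in[0,N]$ and $0\le i\le J$, divide $[-\tau,2N-\tau)$ into $8^i$ half-open intervals of length $m_i=2N8^{-i}$. These are the \textit{windows of level $i$}.

\begin{lemma}[Room for insertion]\label{lem:rich}
There is a constant $c_0\in(0,1)$ such that the following holds with probability at least $1-e^{-cN}$. For every $\tau$ and every $i\le J$, at least a fraction $c_0$ of the windows $I$ of level $i$ satisfy
\begin{equation}\label{rich}
\Lambda(\Ins_I(\cC))\ge c_0(\#\cC_I+1),
\end{equation}
where $\cC=\gamma(\omega)$.
\end{lemma}

We call $I$ \textit{rich} for $\cC$ when \eqref{rich} holds.

\begin{proof}
Taking one point from each occupied triangle $\triangle(o_j,o_{j+1})$ shows that $T(N)\ge aN$ outside an event of probability $e^{-cN}$, for a constant $a>0$.

Consider a chain $z_1,\dots,z_k$, with $z_0=(0,0)$. For $0\le j<k$, let $h_j$ be the horizontal length of the edge $z_jz_{j+1}$, and let $\theta_j$ be the increase in slope at $z_j$. Then $\sum_j(h_j+\theta_j)\le3N$, and Lebesgue measure on chains is $\prod_jh_j\,dh_j\,d\theta_j$. Let $n_\eps$ count those of the $2k$ variables that are less than $\eps$. Fix $L$ with $16e\fC/L^3\le1/2$. Given $K\ge1$, put $\eps=e^{-K}/L$. Then
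\[
\int_0^\infty he^{-Lh+K\one\{h<\eps\}}\,dh\le\frac2{L^2},\qquad
\int_0^\infty e^{-L\theta+K\one\{\theta<\eps\}}\,d\theta\le\frac2L,
\]
and so
\[
\E\sum_{\text{chains in }\omega}e^{k+Kn_\eps}\le e^{3LN}\sum_{k\ge0}\big(16e\fC/L^3\big)^k\le2e^{3LN}.
\]
Outside an event of probability $2e^{-N}$, every chain therefore has $k+Kn_\eps\le(3L+1)N$. Choose $K$ so that this implies $n_\eps\le aN/10$.

Call an edge $z_jz_{j+1}$ of $\gamma(\omega)$ \textit{wide} if $h_j,\theta_j,\theta_{j+1}\ge\eps$ and $z_{j-1},\dots,z_{j+2}$ are points of $\gamma(\omega)$ in a single window of level $i$. There are at least $aN-2n_\eps-C\sqrt N\ge aN/2$ wide edges. A wide edge and the extensions of its two neighbors bound a triangle of insertable points, whose area is
\[
\frac{h_j^2\theta_j\theta_{j+1}}{2(\theta_j+\theta_{j+1})}\ge\frac{\eps^3}4.
\]
A window contains at most $m_i/\eps$ wide edges, and the average window contains at least $am_i/4$. So at least a fraction $a\eps/8$ of the windows contain $am_i/8$ wide edges or more. Since $\#\gamma(\omega)\le(3L+1)N$, at most a fraction $a\eps/16$ contain more than $Cm_i$ points of $\gamma(\omega)$, for a suitable $C$. The lemma follows.
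\end{proof}

\subsection{Entropy increments}

Fix $k$, and let $p=\P(T(N)=k)$. We may assume $p\ge1/N$. Let $\nu$ be the law of $(\omega,\gamma(\omega))$ conditioned on $T(N)=k$.

For $r\le t$, let $\cX_{r,t}$ be the space of pairs $\xi=(\cS,\cC)$, where $\cS$ is a finite subset of $\triangle(o,o_N)_{<t}$ and $\cC\subset\cS_{<r}$. Its reference measure $M_{r,t}$ is defined by
\[
\int\Psi\,dM_{r,t}=\E\sum_{\cC\subset\omega_{<r}}\Psi(\omega_{<t},\cC).
\]
All densities below are taken with respect to these measures. If $r'\le r$ and $r'\le t'\le t$, then restriction maps $\cX_{r,t}$ to $\cX_{r',t'}$. The marginal of a density $\Psi$ under this map is
\begin{equation}\label{marginal}
(\cS',\cC')\longmapsto\E\sum_{\cC:\ \cC_{<r'}=\cC'}\Psi\big(\cS'\cup\omega_{[t',t)},\cC\big).
\end{equation}
Functions on smaller spaces are viewed as functions on larger ones. Let $\mu_{r,t}$ be the density of the marginal of $\nu$ on $\cX_{r,t}$.

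To a window $I=[a,a+m)$ we attach two index pairs,
\[
I^-=(a-m,a)\qquad\text{and}\qquad I^+=(a+m,a+2m),
\]
and we set $V_I=\log(\mu_{I^+}/\mu_{I^-})$. We will twice use the elementary fact that
\begin{equation}\label{absbound}
\E e^{-Y}\le1\quad\Longrightarrow\quad\E Y\ge0\ \text{ and }\ \E|Y|\le\E Y+2.
\end{equation}

\begin{lemma}[Increments are bounded on average]\label{lem:entropy}
There is a shift $\tau$ for which
\[
\sum_{i<J}8^{-i}\sum_{I\text{ of level }i}\E_\nu|V_I|\le CJ.
\]
\end{lemma}

\begin{proof}
Let $v(r,t)=\E_\nu\log\mu_{r,t}$. We have $\mu_{r,t}\le1/p\le N$. By Lemma~\ref{lem:canon}(b), the set $\{\mu_{r,t}>0\}$ has $M_{r,t}$-measure at most $CN^6$. By Jensen's inequality,
\begin{equation}\label{vbound}
-C\log N\le v(r,t)\le\log N.
\end{equation}
If $r'\le r$, then $\mu_{r',t}\ge\mu_{r,t}$ by \eqref{marginal}. If $r\le t'\le t$, then $\E_\nu[\mu_{r,t'}/\mu_{r,t}]\le\int\mu_{r,t'}\,dM_{r,t}=1$. So $v$ is nonincreasing in $r$ and nondecreasing in $t$. Passing from $I^-$ to $I^+$ through the pair $(a-m,a+2m)$ and using \eqref{absbound}, we find
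\[
\E_\nu|V_I|\le2+\big[v(a-m,a+2m)-v(a-m,a)\big]+\big[v(a-m,a+2m)-v(a+m,a+2m)\big].
\]
Now choose $\tau$ uniformly from $[0,N]$, and choose $I$ uniformly among the windows of level $i$. Then $a$ has density at most $1/N$ and lies in $[-N,2N]$. So the average of $\E_\nu|V_I|$ is at most
\[
2+\frac1N\int_{-3N}^{6N}\Big(\big[v(t,t+3m_i)-v(t,t+m_i)\big]+\big[v(t-3m_i,t)-v(t-m_i,t)\big]\Big)\,dt.
\]
The intervals $[m_i,3m_i]$ are disjoint. By monotonicity and \eqref{vbound}, the sum over $i<J$ is at most $2J+C\log N\le CJ$.
\end{proof}

We fix this shift from now on.

\subsection{Tilts}

For $\xi=(\cS,\cC)$, write $\xi+z=(\cS\cup\{z\},\cC\cup\{z\})$.

\begin{definition}
A \textit{tilt} for a window $I$ is a pair $(\Psi,s)$, where $\Psi$ is a probability density on $\cX_{I^+}$ and $s\ge0$ is a measurable function on $\cX_{I^+}$, such that
\begin{equation}\label{tilt}
\Psi(\xi+z)\ge e^{s(\xi)}\Psi(\xi)\quad\text{for all $\xi=(\cS,\cC)$ and $z\in\Ins_I(\cC)\setminus\cS$.}
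\end{equation}
\end{definition}

Inserting a point of $\Ins_I(\cC)$ does not change the restriction of $\xi$ to $\cX_{I^-}$. So \eqref{tilt} is preserved when $\Psi$ is multiplied by a nonnegative function on $\cX_{I^-}$.

\begin{lemma}[Tilts cannot be steep]\label{lem:cap}
Every tilt for $I$ satisfies $\int\one\{I\text{ is rich}\}\,e^s\,\Psi\,dM_{I^+}\le1/c_0$.
\end{lemma}

\begin{proof}
By the Mecke formula and \eqref{tilt},
\[
1\ge\int\sum_{z\in\cC_I}\frac{\Psi(\xi)}{\#\cC_I}\,dM_{I^+}
\ge\int\!\!\int_{\Ins_I(\cC)}\frac{\Psi(\xi+z)}{\#\cC_I+1}\,\Lambda(dz)\,dM_{I^+}
\ge\int\frac{\Lambda(\Ins_I(\cC))}{\#\cC_I+1}\,e^s\,\Psi\,dM_{I^+}.\qedhere
\]
\end{proof}

Let $s_*\ge1$, $R\ge1$ and $\delta\in(0,1]$ be constants to be chosen, and put $\kappa_*=\delta^2(2R+s_*)^2$. A tilt for $I$ is \textit{matched} if its marginal on $\cX_{I^-}$ is $\mu_{I^-}$, if $s\le2s_*$, and if the quantities
\[
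\kappa(I):=\E_\nu\log(\mu_{I^+}/\Psi)\qquad\text{and}\qquad g(I):=\E_\nu\log s
\]
are finite. We take $\Psi=0$ where $\mu_{I^-}=0$. For a matched tilt, define
\[
U=\log(\Psi/\mu_{I^-})\qquad\text{and}\qquad G_I=\{|U|\le R,\ s\le s_*\},
\]
with $U=-\infty$ where $\Psi=0$.

\begin{lemma}[Passing to smaller windows]\label{lem:step}
Suppose that $I$ has a matched tilt. Then its eight subwindows $I_1,\dots,I_8$ have matched tilts satisfying
\[
\frac18\sum_{j=1}^8\kappa(I_j)\le\frac{\kappa(I)}2+\frac{\kappa_*}4,
\qquad
g(I_j)\ge g(I)+\frac\delta2\,\nu(G_I)-2\kappa(I)-\kappa_*.
\]
\end{lemma}

\begin{proof}
\textit{Step 1: steepen the tilt.} Let $F$ be $U$ truncated to the interval $[-R,R+s_*]$. Set
\[
\Psi'=\frac{e^{\delta F}\Psi}{\int e^{\delta F}\Psi\,dM_{I^+}},\qquad s'=(1+\delta\one_{G_I})s\le2s_*.
\]
An insertion increases $U$ by at least $s$. So it never decreases $F$, and on $G_I$ it increases $F$ by at least $s$. Hence $(\Psi',s')$ is a tilt for $I$, and
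\begin{equation}\label{gain}
\E_\nu\log s'\ge g(I)+\tfrac\delta2\,\nu(G_I).
\end{equation}
The range of $\delta F$ has length at most $\sqrt{\kappa_*}$. By Hoeffding's lemma and then Pinsker's inequality,
\[
\kappa':=\E_\nu\log\frac{\mu_{I^+}}{\Psi'}
\le\kappa(I)+\delta(\E_\Psi F-\E_\nu F)+\frac{\kappa_*}8
\le\kappa(I)+\sqrt{\frac{\kappa_*\kappa(I)}2}+\frac{\kappa_*}8
\le2\kappa(I)+\kappa_*.
\]

\textit{Step 2: take marginals.} Let $\Psi_j^\pm$ be the marginals of $\Psi'$ on $\cX_{I_j^\pm}$. Let $s_j$ be the conditional expectation of $s'$ under $\Psi'$, given the restriction to $\cX_{I_j^+}$. Where this is undefined, put $s_j=0$.

Take $(\cS',\cC')\in\cX_{I_j^+}$ and $z\in\Ins_{I_j}(\cC')\setminus\cS'$. Then $z\in\Ins_I(\cC)$ for every $\cC$ in the sum \eqref{marginal}. Moreover, $\cC\mapsto\cC\cup\{z\}$ maps this sum bijectively onto the sum for $(\cS',\cC')+z$. Applying \eqref{tilt} to each term, and then Jensen's inequality, shows that $(\Psi_j^+,s_j)$ is a tilt for $I_j$. Therefore so is $(\Psi_j,s_j)$, where
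\[
\Psi_j:=\Psi_j^+\cdot\mu_{I_j^-}/\Psi_j^-.
\]
Here the ratio is taken to be $0$ where it is undefined. Since $\kappa'<\infty$, the marginal of $\Psi_j$ on $\cX_{I_j^-}$ is $\mu_{I_j^-}$.

\textit{Step 3: estimate the new tilts.} Write $I=[a,a+8m')$. For $1\le j\le10$, let $K_j$ be the relative entropy of $\nu$ with respect to $\Psi'$, after restricting both to $\cX_{a+(j-2)m',\,a+(j-1)m'}$. Then $0\le K_j\le\kappa'$ and $\kappa(I_j)=K_{j+2}-K_j$. So $\sum_j\kappa(I_j)\le2\kappa'$, which gives the first claim.

Finally, the Gibbs variational inequality says that $\log\E_Q[s']\ge\E_P[\log s']-\mathrm{KL}(P\|Q)$ for probability measures $P,Q$. Apply it to the conditional laws of $\nu$ and $\Psi'$ given the restriction to $\cX_{I_j^+}$, and average under $\nu$. By the chain rule, the averaged relative entropy is $\kappa'-K_{j+2}\le\kappa'$. Thus $g(I_j)\ge\E_\nu\log s'-\kappa'$, and \eqref{gain} gives the second claim.
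\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
For the window $I$ of level $0$, the space $\cX_{I^-}$ is a single point, and $\cX_{I^+}$ records the whole configuration. By Lemma~\ref{lem:canon}(a), a matched tilt is given by
\[
\Psi(\cS,\cC)\propto\one\{\cC=\gamma(\cS)\}\exp\big(\one\{\#\cC>k\}\big),\qquad s(\cS,\cC)=\one\{\#\cC=k\}.
\]
Apply Lemma~\ref{lem:step} repeatedly, and let $\kappa_i,g_i$ be the averages of $\kappa(I),g(I)$ over level $i$. Then
\[
g_0=0,\qquad\kappa_0\le1+\log(1/p),\qquad\Sigma:=\sum_{i<J}\kappa_i\le2\kappa_0+J\kappa_*/2.
\]

We need a lower bound on $\nu(G_I)$. Lemma~\ref{lem:cap} and Pinsker's inequality give
\[
\nu(I\text{ is rich},\ s>s_*)\le e^{-s_*}/c_0+\sqrt{\kappa(I)}.
\]
Since $U=V_I-\log(\mu_{I^+}/\Psi)$, \eqref{absbound} gives $\E_\nu|U|\le\E_\nu|V_I|+\kappa(I)+2$. Using $\sqrt\kappa\le c_0/6+2\kappa/c_0$, we obtain
\[
\nu(G_I)\ge\nu(I\text{ is rich})-\frac{e^{-s_*}}{c_0}-\frac{c_0}6-\frac{\E_\nu|V_I|+2}R-\frac{3\kappa(I)}{c_0}.
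\]
Because $p\ge1/N$, Lemma~\ref{lem:rich} shows that the first term has average at least $5c_0/6$ on every level. Choose $s_*$ so that the second term is at most $c_0/6$. By Lemma~\ref{lem:entropy}, we can choose $R$ so that the fourth term, averaged over each level and then over $i<J$, is at most $c_0/6$. Then
\[
\sum_{i<J}8^{-i}\sum_{I\text{ of level }i}\nu(G_I)\ge\frac{c_0J}3-\frac{3\Sigma}{c_0}.
\]
Summing the second inequality of Lemma~\ref{lem:step} now yields
\[
\log(2s_*)\ge g_J\ge\frac{\delta c_0J}6-\frac{4\Sigma}{c_0}-J\kappa_*
\ge J\Big(\frac{\delta c_0}6-\frac{3\kappa_*}{c_0}\Big)-\frac{8\kappa_0}{c_0}.
\]
The constants $s_*$ and $R$ do not depend on $\delta$, so $\kappa_*$ is a constant multiple of $\delta^2$. For small $\delta$, the coefficient of $J$ is therefore positive. Hence $\log(1/p)\ge c\log N-C$.
\end{proof}

\section{Localization and nondegeneracy}\label{sec:local}

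We return to intensity $4$. Proposition~\ref{prop:anti} and the inequality $2S(m)\ge\E|Z(m)|$ provide a constant $\beta\in(0,\frac16]$ such that $S(m)\ge m^{3\beta}$ for all large $m$.

\begin{definition}
A scale $N\ge1$ is \textit{good} if $b:=S(N)$ satisfies $b\ge N^{2\beta}$ and
\begin{equation}\label{good}
S(m)\le b(m/N)^{2\beta}\ \text{ for $m\le N$},\qquad S(m)\le b(m/N)^{3/4}\ \text{ for $m\ge N$}.
\end{equation}
\end{definition}

There are arbitrarily large good scales. Indeed, given a large $N_0$, let $N_1$ maximize $S(m)/m^{3/4}$ over $m\ge N_0$. This is possible by Lemma~\ref{lem:rate}. Then let $N$ maximize $S(m)/m^{2\beta}$ over $0<m\le N_1$. Both inequalities in \eqref{good} follow. Moreover $S(N)/N^{2\beta}\ge N_0^\beta$, which forces $N\to\infty$ as $N_0\to\infty$.

In this section and the next, $N$ is a good scale and $b=S(N)$. Constants do not depend on $N$. Since $S(m)<b$ for $m<N$, we have
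\begin{equation}\label{attained}
\E Z(N)^-=b.
\end{equation}
Put $\sigma(m)=b(m/N)^{2\beta}$. Then $\sigma(m)\ge m^{2\beta}$, and $S(m)\le4\sigma(m)$ for $m\le4N$. The main result of the section is the following.

\begin{proposition}[Behavior at good scales]\label{prop:good}\
\begin{enumerate}
\item[(a)] \textup{(Localization)} For $0<m\le N$ and $y>0$,
\[
\P(\text{some longest chain from $o$ to $o_m$ has a point with $|\eta|>y$})\le C\sigma(m)m^3/y^2.
\]
\item[(b)] \textup{(Nondegeneracy)} There is no sequence of good scales $N\to\infty$ along which $Z(N)/b\to-1$ in probability.
\end{enumerate}
\end{proposition}

Both parts need bounds on $Z(o,w)$ that are uniform in $w$. The first lemma combines a net with Ottaviani's maximal inequality. We write $x(w)$ for the abscissa of $w$.

\begin{lemma}[Flags of small energy]\label{lem:max}
For each $\theta\in(0,\frac14]$ there are $\eps_\theta,K_\theta>0$ such that the following holds. Let $h>0$, $x_0\in[h/2,h]$, $0<\lambda\le\eps_\theta h$ and $r\in\R$. Let $\mathcal W$ be the set of flags $w\succ o$ with $x(w)\in[x_0,h]$ and $\cE(o,w)\le\lambda$. Then
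\[
\P\Big(\sup_{w\in\mathcal W}Z(o,w)>r+\alpha\theta\lambda+2S(2\theta h)\Big)\le K_\theta\sup_{x_0\le\ell\le(1+2\theta)h}\P(Z(\ell)>r).
\]
\end{lemma}

\begin{proof}
We first cover $\mathcal W$ by a number of cells that depends only on $\theta$. Each cell will have a target flag $w'$ such that, for all $w$ in the cell,
\begin{equation}\label{net}
\begin{gathered}
w\prec w',\qquad\ell(w,w')\le2\theta h,\qquad x_0\le\ell(o,w')\le(1+2\theta)h,\\
\ell(o,w')-\ell(o,w)-\ell(w,w')\le\theta\lambda.
\end{gathered}
\end{equation}
Replace the coordinates $(x,\eta,\pi)$ by $(x/h,\,\eta/\sqrt{\lambda h^3},\,\pi/\sqrt{\lambda h})$. This divides $\cQ$ by $\lambda$, and divides $A$ and $B$ by $\sqrt{\lambda/h}$. By Lemma~\ref{lem:energy}, when $\lambda/h$ is small, the rescaled set $\mathcal W$ lies in a fixed compact set with abscissae in $[\frac12,1]$.

For $w_0$ in this compact set, follow the cubic joining $o$ to $w_0$ for a further horizontal distance $\theta$, and let $w'$ be the flag reached. The continuous function
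\[
w\mapsto\cQ(o,w)+\cQ(w,w')-\cQ(o,w')
\]
vanishes at $w_0$. So $w_0$ has a neighborhood on which this function and $|x(w)-x(w_0)|$ are both less than $\theta/2$. Take a finite subcover, and return to the original coordinates. The pairs $(o,w)$, $(w,w')$ and $(o,w')$ all have $|A|+|B|=O_\theta(\sqrt{\lambda/h})$. As $\lambda/h\to0$, they therefore satisfy $\cE=\cQ+o(\lambda)$, and their affine lengths are within $o(h)$ of their horizontal lengths, uniformly. With \eqref{loss}, this proves \eqref{net} when $\eps_\theta$ is small.

Now take finitely many flags in one cell, ordered by abscissa. Consider the event that $w$ is the first of them with $Z(o,w)>r+\alpha\theta\lambda+2S(2\theta h)$. This event depends only on $\omega_{<x(w)}$. It is thus independent of $\{Z(w,w')\ge-2S(2\theta h)\}$, which has probability at least $\frac12$. If both occur, then $Z(o,w')>r$ by concatenation and \eqref{net}. So the probability that such a $w$ exists is at most $2\P(Z(o,w')>r)$.

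Chains are defined by strict inequalities, so $w\mapsto Z(o,w)$ is lower semicontinuous. Exhausting a countable dense subset extends the bound to the whole cell. Now sum over cells.
\end{proof}

\begin{lemma}[All flags]\label{lem:all}
For $1\le m\le2N$ and $\lambda>0$,
\[
\P\Big(Z(o,w)>\lambda+\tfrac\alpha2\cE(o,w)\text{ for some }o\prec w\prec o_m\Big)\le C\sigma(m)/\lambda.
\]
\end{lemma}

\begin{proof}
Let $a=\min(1,\alpha/4)$ and $\theta=\min(\frac14,\frac a{3\alpha})$. We may assume $\lambda\ge24\sigma(m)/a$, so that $2S(m)\le a\lambda/3$.

First consider a flag $w$ as in the statement with $\cE(o,w)\le\eps_\theta x(w)$. Choose $h=2^{-i}m$ with $x(w)\in[h/2,h]$. Let $k\ge0$ be minimal with $\cE(o,w)\le2^k\lambda$. Then $Z(o,w)>a2^k\lambda$. Apply Lemma~\ref{lem:max} with $x_0=h/2$, energy bound $\min(2^k\lambda,\eps_\theta h)$, and $r=a2^k\lambda/3$. For given $i$ and $k$, such a flag exists with probability at most
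\[
\frac{CS(2h)}{2^k\lambda}\le C\,2^{-2\beta i-k}\,\frac{\sigma(m)}\lambda.
\]
This is summable over $i,k\ge0$.

If instead $\cE(o,w)>\eps_\theta x(w)$, then Lemma~\ref{lem:energy} gives $\frac\alpha2\cE(o,w)\ge\eps\,\ell(o,w)$ for a constant $\eps>0$. Apply Lemma~\ref{lem:union} with $\psi(\ell)=(\alpha+\eps)\ell+\lambda-2$. By \eqref{conc}, such a flag exists with probability at most $Cm^6e^{-c\lambda}$. Since $1\le m^{2\beta}\le\sigma(m)\le\lambda$, this is at most $C\sigma(m)/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}(a)]
We may assume $y\le m^2$, since otherwise the event is empty. If $m\le1$, then $\sigma(m)\ge m$ and the bound is trivial. So let $m\ge1$.

Suppose that a longest chain has a point with $|\eta|>y$, and let $w$ be the flag at this point from Lemma~\ref{lem:split}. The pair $(o,w)$ has $A=\eta(w)/x(w)^2$. By Lemma~\ref{lem:energy}, $\frac\alpha2\cE(o,w)\ge4\lambda$, where $\lambda=cy^2/m^3$ for a suitable $c$. We may assume $\lambda\ge1$. Outside the event of Lemma~\ref{lem:all} and its mirror version, \eqref{split} gives
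\[
Z(m)\le(\lambda-4\lambda)+\lambda+1\le-\lambda.
\]
This last event has probability at most $\sigma(m)/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}(b)]
Suppose that such a sequence exists. Choose a constant $R$ so that the bound in Lemma~\ref{lem:all}, with $\lambda=Rb$, is at most $0.01$ for all $m\le2N$. Put $R'=2(R+1)/\alpha$, and choose $\theta$ so that
\[
\theta+\alpha\theta R'+4(2\theta)^{2\beta}\le0.05.
\]
Let $h=N/(1+2\theta)$ and $r=-(1-\theta)b+2S(2\theta N)$. For $h\le\ell<N$, we have $Z(N)\ge Z(\ell)+Z(o_\ell,o_N)$, with independent summands. The second is at least $-2S(2\theta N)$ with probability at least $\frac12$. Hence
\[
\sup_{h\le\ell\le N}\P(Z(\ell)>r)\le2\,\P\big(Z(N)>-(1-\theta)b\big)\to0.
\]
Since $b=o(N)$, Lemma~\ref{lem:max} applies with $x_0=h$ and $\lambda=R'b$. With probability tending to one, all flags with $x(w)=h$ and $\cE(o,w)\le R'b$ thus satisfy $Z(o,w)\le-0.95b$.

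Next, with probability at least $0.99$, all flags $o\prec w\prec o_{2h}$ with $\cE(o,w)>R'b$ satisfy
\[
Z(o,w)-\alpha\cE(o,w)\le Rb-\tfrac\alpha2R'b=-b.
\]
The mirror statements also hold. So \eqref{split}, with $m=2h$ and $x(w)=h$, shows that $Z(2h)\le-1.9b+1$ with probability at least $0.97$ for large $N$. Therefore $S(2N)\ge1.8b>2^{3/4}b$, which contradicts \eqref{good}.
\end{proof}

\section{The lower tail}\label{sec:tail}

This section carries out the corridor count from Section~\ref{sec:ideas}.

\begin{proposition}[Lower tail at good scales]\label{prop:tail}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item[(a)] For every good scale $N$, we have $\E\exp\big(Z(N)^-/(Cb)\big)\le2$.
\item[(b)] For each integer $K\ge1$ and all sufficiently large good scales $N$,
\[
\P\big(Z(N)<-CK^{1-\beta}b\big)\le e^{-K^3}.
\]
\end{enumerate}
\end{proposition}

For $0<m\le N$, define
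\[
d(m)=b(m/N)^\beta,\qquad\rho(m)=\big(d(m)m^3\big)^{1/2},\qquad\zeta=(3+\beta)/2.
\]
Thus $d(m)\ge\sigma(m)\ge S(m)$, and $\rho(m)$ is proportional to $m^\zeta$. For $r\ge1$, define $Y_r(m)$ in the same way as $Z(m)$, but using only points with $|\eta|\le r\rho(m)$. Proposition~\ref{prop:good}(a) gives
\begin{equation}\label{YZ}
\P\big(Y_r(m)\ne Z(m)\big)\le Cr^{-2}(m/N)^\beta.
\end{equation}
All corridors must meet at the two endpoints. To keep them disjoint, we use shorter and thinner blocks near the ends.

\begin{lemma}[Disjoint corridors]\label{lem:corridor}
There is a constant $c_1\in(0,1)$ such that the following holds. Suppose $d(m)\le m\le N$. Let $J,K\ge1$ be integers, let $r\ge1$, and put $\Gamma=JrK^{-\zeta}$. Assume that $\Gamma\,(d(m)/m)^{\beta/2}\le c_1$.

Then there are deterministic lengths $\ell_{j,e}\le m/K$, indexed by $1\le j\le J$ and by $e$ in a finite set, and independent random variables $Y_{j,e}$ with the laws of $Y_r(\ell_{j,e})$, such that
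\begin{gather}
\sum_e(\ell_{j,e}/m)^\beta\le CK^{1-\beta}\quad\text{for each $j$},\label{lengths}\\
Z(m)\ge\max_{j\le J}\sum_eY_{j,e}-C(1+\Gamma^2)\,d(m).\label{corridor}
\end{gather}
If $\Gamma\le c_1$, then \eqref{corridor} also holds with $Y_1(m)$ on the left.
\end{lemma}

\begin{proof}
\textit{Step 1: blocks.} Let $i_*\ge0$ be the largest integer with $2^{-i_*}m\ge d(m)$. For $0\le i\le i_*$, \textit{generation $i$} consists of the interval $[2^{-i-2}m,2^{-i-1}m]$ and its mirror image in $[0,m]$. Cut generation $i$ into $8K$ blocks $e$ of length $2^{-i-4}m/K$. The blocks cover $[0,m]$ except for two end intervals, whose total length is at most $d(m)$.

\textit{Step 2: center curves.} Let $\varphi$ be the quadratic B-spline with knots $\frac18,\frac38,\frac58,\frac78$. It is $C^1$, positive on $(\frac18,\frac78)$, and zero elsewhere. Set
\[
f(x)=\sum_{i=0}^{i_*}2^{-i\zeta}\big[\varphi(2^ix/m)+\varphi(2^i(m-x)/m)\big].
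\]
On generation $i$, only the terms with index $i-1$, $i$ or $i+1$ contribute. Their knots are multiples of $2^{-i-4}m$. So $f$ is quadratic on each block, and on generation $i$ we have
\[
c2^{-i\zeta}\le f\le C2^{-i\zeta},\qquad|f''|\le C2^{i(2-\zeta)}m^{-2}.
\]
The upper bounds also hold on the end intervals with $i=i_*$, and $f$ vanishes near $0$ and $m$. Let
\[
f_j=jC_1rK^{-\zeta}\rho(m)f,\qquad1\le j\le J,
\]
with a constant $C_1$ chosen in Step 3. Since $2-\zeta=(1-\beta)/2$,
\begin{equation}\label{curv}
|f_j''|\le C\Gamma\,(d(m)/m)^{\beta/2},\qquad
\int_0^m(f_j'')^2\le C\Gamma^2d(m)\sum_{i\ge0}2^{-i\beta}\le C\Gamma^2d(m).
\end{equation}
For small $c_1$ we have $|f_j''|\le1$. Then $y=x^2+f_j(x)$ is a strictly convex curve with end flags $o$ and $o_m$.

\textit{Step 3: independent tubes.} Over a block $e$, the $j$th curve is a parabola with leading coefficient $a=1+f_j''/2\in[\frac12,\frac32]$. Let $(x_1,y_1,p_1)$ be its left end flag, and let $\ell_{j,e}=a^{1/3}|e|$. The map
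\[
(x,y)\mapsto\big(x_1+a^{-1/3}x,\ y_1+p_1a^{-1/3}x+a^{1/3}y\big)
\]
preserves area and chains. It sends the arc of $y=x^2$ from $o$ to $o_{\ell_{j,e}}$ onto this parabola. Define $Y_{j,e}$ as $Y_r(\ell_{j,e})$ evaluated on the preimage of $\omega$.

In generation $i$ we have $\ell_{j,e}\le2^{-i}m/K$, which gives \eqref{lengths}. The variable $Y_{j,e}$ uses only points over the interior of $e$ whose vertical distance from the $j$th curve is at most
\[
2r\rho(\ell_{j,e})\le2^{1-i\zeta}rK^{-\zeta}\rho(m).
\]
Consecutive curves are at vertical distance at least $cC_12^{-i\zeta}rK^{-\zeta}\rho(m)$. If $C_1$ is large, all these tubes are disjoint, so the $Y_{j,e}$ are independent.

\textit{Step 4: concatenation.} For each $j$, the optimal chains in the blocks concatenate to a chain from $o$ to $o_m$. For $|t|\le1$ we have $(1+t/2)^{1/3}\ge1+t/6-t^2$. Since $\int_0^mf_j''=0$, this gives
\[
\sum_e\ell_{j,e}\ge\int_0^m(1+f_j''/2)^{1/3}-2d(m)\ge m-C(1+\Gamma^2)\,d(m),
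\]
by \eqref{curv}. This proves \eqref{corridor}. All the points used have $|\eta|\le C\Gamma\rho(m)$, which proves the last assertion when $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
We apply Lemma~\ref{lem:corridor} twice. The first application gives an exponential moment for chains confined to a tube. The second uses that moment for each block.

\textit{Part (a).} We show more: there is a constant $C_2$ such that
\begin{equation}\label{expmoment}
\E\exp\Big(\frac{Y_1(m)^-}{C_2d(m)}\Big)\le2\quad\text{for all $0<m\le N$.}
\end{equation}
This implies (a), since $Y_1(N)\le Z(N)$. If $d(m)>m$, then $Y_1(m)^-\le\alpha d(m)$ and \eqref{expmoment} is trivial. So assume $d(m)\le m$.

Given $K$, take $r=C_3\sqrt K$ and $J=\lfloor c_1K/C_3\rfloor$. Then $\Gamma\le c_1$, because $\zeta\ge3/2$. Suppose $J\ge1$, and fix $j$. By \eqref{YZ} and \eqref{lengths}, we can choose the constant $C_3$ so that, with probability at least $\frac34$, every $Y_{j,e}$ agrees with its unrestricted version. The unrestricted versions have the laws of $Z(\ell_{j,e})$, so the sum of their negative parts has mean at most $\sum_ed(\ell_{j,e})\le CKd(m)$. By Markov's inequality, for a suitable $C$,
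\[
\P\Big(\sum_eY_{j,e}<-CKd(m)\Big)\le\frac12.
\]
By independence and \eqref{corridor}, $\P(Y_1(m)<-CKd(m))\le2^{-\lfloor c_1K/C_3\rfloor}$ for all $K\ge1$, with a larger $C$. This proves \eqref{expmoment}.

\textit{Part (b).} Take $m=N$, $r=1$ and $J=K^2$, so that $\Gamma^2=K^{1-\beta}$. The hypotheses of Lemma~\ref{lem:corridor} hold for large $N$, since $d(N)/N=b/N\to0$. Let $d_*=K^{-\beta}b$. Then $d(\ell_{j,e})\le d_*$, and \eqref{lengths} gives $\sum_ed(\ell_{j,e})\le CKd_*$. By \eqref{expmoment} and Jensen's inequality,
\[
\E\exp\Big(\sum_e\frac{Y_{j,e}^-}{C_2d_*}\Big)\le\prod_e2^{d(\ell_{j,e})/d_*}\le2^{CK}.
\]
So $\P(\sum_eY_{j,e}<-CKd_*)\le e^{-K}$ for each $j$, with a larger $C$. These $K^2$ events are independent, and $Kd_*=K^{1-\beta}b$. The claim follows from \eqref{corridor}.
\end{proof}

\section{Proofs of theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:anti}]
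Let $N=n^{1/3}$. Map $\cT$ affinely onto the closure of $\triangle(o,o_N)$, sending $(0,0)$ and $(1,1)$ to the points of $o$ and $o_N$. A Poisson process of intensity $n\fp$ is sent to one whose intensity lies between $4\fc$ and $4\fC$. Lemma~\ref{lem:poisson} and Proposition~\ref{prop:anti} give
\[
\P(\sL_n=k)\le\P(T(N)=k)+Cn^{-1/6}\le Cn^{-c}.
\]
The variance bound follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
At a good scale, $\E|Z(N)|\le2b$. So there are good scales $N_i\to\infty$ such that $Z(N_i)/b_i$ converges in law to some $X$, where $b_i=S(N_i)\ge N_i^{2\beta}$.

By Proposition~\ref{prop:tail}(a), the negative parts are uniformly integrable. Hence $\E X^-=1$ by \eqref{attained}. If $X$ were constant, it would equal $-1$, contrary to Proposition~\ref{prop:good}(b). So $X$ is nonconstant.

Proposition~\ref{prop:tail}(b) gives $\P(X<-CK^{1-\beta})\le e^{-K^3}$ for every integer $K\ge1$. Since $3/(1-\beta)>3+\beta$, it follows that $\P(X<-u)\le\exp(-u^{3+\beta})$ for large $u$. Finally, Lemma~\ref{lem:poisson} transfers the convergence to $\sL_{n_i}$, where $n_i=\lfloor N_i^3\rfloor$.
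\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notKPZ}]
Along the sequence $(n_i)$, two normalizations of $\sL_n$ have nonconstant limits $X$ and $X'$. By the convergence of types theorem, $X'$ has the law of $aX+a'$ for some $a>0$ and $a'\in\R$. The tail estimate now follows from Theorem~\ref{thm:limit}.

This estimate fails for Gaussian laws. It also fails for each Tracy--Widom law and its reflection, since the logarithms of the two Tracy--Widom tails have orders $-u^3$ and $-u^{3/2}$ \cite[Theorem 1.3]{RRV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $D(N)=-\E Z(N)$, for arbitrary $N$. By Lemma~\ref{lem:poisson}, it suffices to treat $D$. Let $Z_1(m),Z_2(m),\dots$ be independent copies of $Z(m)$. We claim that
\begin{equation}\label{select}
D(N)\ge\E\max_{j\le M}Z_j(m)-3\alpha\qquad\text{whenever $N\ge2$ and $M^2m^4\le cN^3$.}
\end{equation}

Divide $[0,k(N+m)+N]$ into $k+1$ gaps of length $N$, separated by $k$ intervals $[x,x+m]$. Over each such interval, translate $\triangle(o_x,o_{x+m})$ vertically by $m^2,2m^2,\dots,Mm^2$. The translates are disjoint. Select one containing the longest chain.

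The two flags that bound a gap have $\pi=0$, and their values of $\eta$ differ by at most $Mm^2$. By Lemma~\ref{lem:energy}, for small $c$ this pair has energy at most $1$, and so affine length at least $N-1$. The selected flags are independent of the points over the gaps. Concatenating and letting $k\to\infty$, we obtain
\[
\alpha(N+m)\ge\alpha m+\E\max_{j\le M}Z_j(m)+\E T(N-1).
\]
Thinning gives $\E T(N-1)\ge(1-1/N)^3\,\E T(N)\ge\E T(N)-3\alpha$. This proves \eqref{select}.

The variable $Z(1)$ is unbounded above. So \eqref{select}, with $m=1$ and $M$ arbitrary, shows that $D(N)\to\infty$. Next take $M=2$ and $m=\sqrt N$. By Proposition~\ref{prop:anti}, for large $N$,
\[
D(N)+D(m)\ge\tfrac12\,\E|Z_1(m)-Z_2(m)|-3\alpha\ge2N^c.
\]
So for every large $N$, at least one of $D(N)$ and $D(\sqrt N)$ is at least $N^c$.
\end{proof}

\end{document}
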